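\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{mdframed}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}

\begin{document}

\title[Analyticity and rigidity of stationary black holes]
{On the analyticity and rigidity of smooth stationary black holes in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the set on which a smooth stationary or time-periodic Einstein metric fails to be analytic, if spatially compact and nonempty, supports a conserved null dust. When no such dust exists, this gives Hawking's rigidity theorem in every dimension, without analyticity or smallness assumptions. The proof combines a parameter-dependent family of tensor norms, a Morawetz identity, and a compactness argument.
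\end{abstract}
\maketitle

\section{\bf Introduction}

This article gives a method for proving that a stationary Einstein metric is real analytic in the ergoregion, where the reduced field equations are hyperbolic. We show that analyticity can only fail on a set that is able to confine a conserved distribution of null particles of zero energy. We deduce that a smooth rotating black hole of any dimension, with non-degenerate horizon, is axisymmetric if it confines no such distribution.

Local propagation of analyticity for nonlinear hyperbolic systems and equations of principal type goes back to S.~Alinhac and G.~M\'etivier \cite{AM1,AM2}. Global results for semilinear equations have been obtained by C.~Laurent and C.~Loyola, see \cite{LL}. In an ergoregion there are two further difficulties. The space of orbits of the stationary field need not have a time function; already for the Kerr metric it contains closed timelike curves. Moreover, no coordinates are known in which to look for analyticity. We therefore estimate covariant derivatives of the curvature, as S.~Bando \cite{Ban} did for the Ricci flow, and we replace the time function by a multiplier of Morawetz type, cf.\ \cite{MRS}. The new tool, developed in Section~3, is a family of tensor norms concentrated along this multiplier. The norms depend on a parameter, which is optimized separately at each order of differentiation.

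S.W.~Hawking's rigidity theorem \cite{Haw} states that a rotating stationary vacuum black hole has a second, axial symmetry. It was extended to higher dimensions by S.~Hollands, A.~Ishibashi and R.M.~Wald \cite{HIW} and by V.~Moncrief and J.~Isenberg \cite{MI}. These results assume that the metric is analytic. By a theorem of H.~M\"uller zum Hagen \cite{MzH}, this is automatic where the stationary field $T$ is timelike, but his theorem does not apply in the ergoregion.

For smooth metrics in four dimensions, S.~Alexakis, A.D.~Ionescu and S.~Klainerman constructed the second Killing field near the horizon \cite{AIK1} and extended it globally for metrics close to Kerr \cite{AIK2}. The extension uses Carleman estimates across hypersurfaces which are convex along the null geodesics orthogonal to $T$, see \cite{IK}. They identified the trapping of these geodesics as the main obstruction \cite{IKrev}. Recently A.F.~Radu treated the four-dimensional problem under a nontrapping assumption \cite{Rad1} and for small angular momentum \cite{Rad2}. Y.~Huang, J.~Li, J.~Li and X.-P.~Zhu \cite{HLLZ} proved uniqueness of the smooth, four-dimensional, asymptotically flat vacuum black hole with a single non-degenerate horizon; see also \cite{Ext,Mult}. In higher dimensions, O.L.~Petersen \cite{Pet} constructed the second Killing field near the horizon. To our knowledge, no theorem extending it through a general ergoregion is available there. A similar gap exists for time-periodic vacuum spacetimes. S.~Alexakis and V.~Schlue \cite{AS} proved that they are stationary near infinity, and left open the extension to the interior.

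To be precise, let $(M,g)$ be a smooth Lorentzian manifold of dimension $n+1\geq 4$ with
\begin{equation}\label{Ein}
{\rm Ric}(g)=\lambda g,\qquad \lambda\in\R .
\end{equation}
Let $G=\R$ or $G=\Z$ act freely and properly on $M$ by isometries, and put $\Sigma:=M/G$. We write $T$ for the generator of the action if $G=\R$, and set $T:=0$ if $G=\Z$. Invariant tensor fields are regarded as sections over $\Sigma$. The null covectors of zero energy form the set
$$\cN:=\{\xi\in T^*M/G:\ \xi\neq0,\ g(\xi,\xi)=0,\ \xi(T)=0\}.$$
For an invariant vector field $X$ let $\pi_X(\xi):=\xi_\mu\xi_\nu\nabla^\mu X^\nu$. We say that a compact set $\mathcal C\subset\Sigma$ \emph{traps null dust} if there is a nonzero positive Radon measure $\omega$, with compact support in $\cN|_{\mathcal C}$, such that
\begin{equation}\label{dust}
\int \pi_X\,d\omega=0\qquad\text{for all invariant vector fields }X.
\end{equation}
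In other words, the stress tensor $\int\xi\otimes\xi\,d\omega$ is divergence free.

We call $g$ \emph{analytic} at a point if its components are analytic in some smooth chart around that point. The remaining points form a closed invariant set, whose image in $\Sigma$ is denoted by $\cS$. Our regularity result is the following.

\begin{theorem}\label{T1}
Suppose that $\cS$ is compact and nonempty. Then $\cS$ traps null dust.
\end{theorem}

By a \emph{regular black hole exterior} we mean a smooth time-oriented solution $(\bar M,g)$ of \eqref{Ein}, with interior $M$ and boundary $\cH$, which has the following properties.
\begin{itemize}
\item[(A1)] $\bar M=\R\times\bar\Sigma$ and $T=\partial_t$ is Killing. The manifold $\bar\Sigma$ is connected and simply connected, with compact nonempty boundary. The horizon $\cH=\R\times\partial\bar\Sigma$ is null, and future timelike vectors point outward along it.
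\item[(A2)] If $\bar\Sigma$ is not compact, then $g(T,T)\to-\ell$ at infinity for some $\ell\in(0,\infty]$. If $\ell<\infty$, curves tending to infinity have infinite length in the quotient metric $g-T^\flat\otimes T^\flat/g(T,T)$.
\item[(A3)] An invariant neighborhood of $\cH$ carries a Killing field $K$. Along $\cH$, this field is future directed, null and tangent to $\cH$, it commutes with $T$, and $\nabla_KK=\kappa K$ with $\kappa>0$.
\end{itemize}
These conditions hold in every dimension for asymptotically flat, $I^+$-regular vacuum black holes with non-degenerate horizon. For (A1) and (A2) see \cite[Sections~2 and~4]{CC}. Non-degeneracy means that $\cH$ has a $T$-invariant future null generator with constant surface gravity $\kappa>0$. Petersen's theorem \cite[Section~1.1.4]{Pet} extends this generator to a Killing field as in (A3). For $\lambda\ne0$ we take (A3) as a hypothesis.

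\begin{theorem}\label{T2}
{\rm ($G=\R$).} Let $(\bar M,g)$ be a regular black hole exterior of dimension $n+1\ge4$. Suppose that no compact subset of $\Sigma=M/\R$ traps null dust. Then the following hold.
\begin{itemize}
\item[(a)] The metric $g$ is analytic in $M$.
\item[(b)] For each component of $\cH$, the field $K$ near that component extends to a complete Killing field on $\bar M$ which commutes with $T$.
\item[(c)] If $T$ is not everywhere tangent to the generators of $\cH$, then $U(1)$ acts effectively on $M$ by isometries which commute with the flow of $T$.
\end{itemize}
\end{theorem}

For time-periodic spacetimes we obtain

\begin{theorem}\label{T3}
{\rm ($G=\Z$).} Let $M=\R\times\Sigma_0$ be connected and simply connected, and let $g$ be a smooth solution of \eqref{Ein} which is invariant under $t\mapsto t+1$. Let $\mathcal C\subset\Sigma_0$ be compact with connected nonempty complement, and let $K$ be a timelike Killing field on $\R\times(\Sigma_0\setminus\mathcal C)$. If $(\R/\Z)\times\mathcal C$ traps no null dust, then $g$ is analytic and $K$ extends to a Killing field on $M$.
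\end{theorem}

\begin{remark}
(a) Theorem~\ref{T2} assumes neither closeness to a known solution nor a particular horizon topology. It allows asymptotically flat and asymptotically anti-de~Sitter exteriors, as well as regions between two horizons. In the four-dimensional asymptotically flat case the results quoted above are stronger.
\smallskip\\
(b) The hypothesis on null dust holds whenever there is a pseudoconvex function of the kind used in \cite{AIK2}. As a condition on a compact set it is strictly weaker than the existence of such a function. It holds for the singly spinning Myers--Perry metrics with $|a|\le r_+$. These assertions are proved in Section~5.3.
\smallskip\\
(c) We do not prove rigidity unconditionally, nor under the sole assumption that no null geodesic orthogonal to $T$ is trapped. Indeed, \eqref{dust} is satisfied not only by periodic rays, but also by networks of ray segments whose momenta balance at the vertices. Without any hypothesis on trapping, our proof shows that a counterexample to rigidity satisfying (A1)--(A3) must trap null dust in the non-analytic part of its ergoregion.
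\qed
\end{remark}

\textbf{Notations:}
The following conventions apply in all sections.
\begin{mdframed}
\begin{itemize}
\item $R$ is the covariant curvature tensor and $R_j:=\nabla^jR$. The first $j$ of its $j+4$ slots are called \emph{derivative slots}; the first slot belongs to the outermost derivative.
\item $\Box:=\nabla^\mu\nabla_\mu$, $\ p(\xi):=g(\xi,\xi)$, and $\tau(\xi):=\xi(T)$.
\item $s$ is a fixed integer with $s>\frac12\dim\Sigma$.
\end{itemize}
\end{mdframed}

\section{\bf Multipliers and analytic points}

\subsection{\bf Morawetz multipliers}
We first restate the hypothesis in dual form. The same duality is familiar for stationary varifolds, cf.\ \cite{Whi}.

\begin{lem}\label{dual}
A compact set $\mathcal C\subset\Sigma$ traps no null dust if and only if there is an invariant vector field $X$ with $\pi_X>0$ on $\cN|_{\mathcal C}$.
\end{lem}
\begin{proof}
Such a field clearly excludes \eqref{dust}. Conversely, let $\cN^1$ be the compact set of unit covectors in $\cN|_{\mathcal C}$, for some fiber norm. If no such field exists, the linear space $\{\pi_X|_{\cN^1}\}$ is disjoint from the open convex cone of positive functions in $C(\cN^1)$. The Hahn--Banach theorem gives a nonzero functional which vanishes on the space and is nonnegative on the cone. It is represented by a positive measure satisfying \eqref{dust}.
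\end{proof}

\subsection{\bf A criterion for analyticity}
The next facts are standard.

\begin{lem}\label{crit}
\begin{itemize}
\item[(a)] The metric is analytic at $z\in M$ if and only if there is $C$ such that $|R_j|\le C^{j+1}j!$ for all $j$ in a fixed neighborhood of $z$. Here the norm is that of any Riemannian metric.
\item[(b)] The charts in which $g$ is analytic are analytically compatible.
\item[(c)] A solution of \eqref{Ein} is analytic wherever it has a timelike Killing field.
\end{itemize}
\end{lem}
\begin{proof}
(a) In a chart, $R_{i+1}$ is the sum of $\partial R_i$ and $i+4$ products of Christoffel symbols with $R_i$. If $g$ is analytic, apply Cauchy's estimate on $j$ nested complex polydiscs with gaps of order $1/j$. Each step costs a factor $Cj$, and the bound follows.

Conversely, let $\mathcal R(v)$ be the array of components of $R$ at $\exp_z v$ in a radially parallel frame. The $j$-th derivative of $t\mapsto\mathcal R(tv)$ is obtained by inserting the velocity of the geodesic into all derivative slots of $R_j$. It is thus bounded by $C(C|v|)^jj!$ on $[0,1]$. By Taylor's formula, for small $v$,
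$$\mathcal R(v)=\sum_j\frac1{j!}R_j(z)(v,\dots,v,\cdot,\cdot,\cdot,\cdot),$$
and the series converges for small complex $v$ as well. In normal coordinates the metric at $v$ is given by scalar products of Jacobi fields along $t\mapsto\exp_z(tv)$. These solve a linear differential equation whose coefficients, formed from $\mathcal R(tv)$ and $v$, are analytic in $(t,v)$. Hence $g$ is analytic in normal coordinates.

(b) The exponential map of an analytic metric is analytic. So each such chart is analytically related to the normal coordinates at any of its points.

(c) This is the argument of \cite{MzH}, which is independent of $n$ and $\lambda$. Local elliptic theory gives harmonic coordinates in which the Killing field is $\partial_0$. In these coordinates \eqref{Ein} is an analytic elliptic system with principal part $\sum_{i,j\ge1}g^{ij}\partial_i\partial_j$. Smooth solutions of such systems are analytic \cite{Mor}.
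\end{proof}

\section{\bf Parameter-dependent norms}

In this section and the next, we assume that $\cS$ is compact and traps no null dust. Our aim is to show that $\cS=\emptyset$.

\subsection{\bf Construction of the norms}
By Lemma~\ref{dual} there are an invariant vector field $X_0$ and a compact neighborhood $D\subset\Sigma$ of $\cS$, with smooth boundary, such that $\pi_{X_0}>0$ on $\cN|_D$. Note that $g$ is analytic over $\partial D$.

Finsler's lemma \cite{Fin} states that if a quadratic form $q_1$ is positive on the nonzero zeros of a quadratic form $q_2$, then $q_1+\beta q_2$ is positive definite for some $\beta\in\R$. At each point of $D$ we apply it first to $(\pi_{X_0},p)$ on the kernel of $\tau$, and then to $(\pi_{X_0}+\beta p,\tau^2)$. A partition of unity gives smooth functions $\beta,\beta'$ such that $\pi_{X_0}+\beta p+\beta'\tau^2$ is positive definite over $D$.

Choose invariant vector fields $E_1,\dots,E_m$ which span $TM$ over a neighborhood of $D$, and put
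$$X_y:=X_0+\sum_{a=1}^my_aE_a,\qquad \xi_a:=\xi(E_a),\qquad e(\xi):=\sum_{a=1}^m\xi_a^2 .$$
After multiplying the $E_a$ by a small constant, we have for some $c>0$
\begin{equation}\label{pos}
\pi_{X_y}+\beta p+\beta'\tau^2\ge c\,e\quad\text{over }D,\qquad |y|\le1 .
\end{equation}

Fix $\delta\in(0,1)$. It will be chosen small, depending only on the objects introduced so far. Set
$$F_0:=X_y,\qquad F_a:=\delta E_a\quad(1\le a\le m),\qquad h:=\sum_{\alpha=0}^mF_\alpha\otimes F_\alpha .$$
For an invariant covariant tensor field $S$ of rank $N$, let $\hat S$ be the array of components $S(F_{\alpha_1},\dots,F_{\alpha_N})$. It is a function on $D$ with values in $(\R^{m+1})^{\otimes N}$. We define
$$|S|_y:=|\hat S|,\qquad \|S\|_y^2:=\int_D|S|_y^2\,d\sigma .$$
The pointwise inner product $\langle\cdot,\cdot\rangle$ of this norm is contraction with $h$ in every slot. The density $d\sigma$ on $\Sigma$ is the one induced by the volume density of $g$. For every invariant vector field $J$ the divergence theorem gives
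\begin{equation}\label{div}
\Big|\int_D\nabla_\mu J^\mu\,d\sigma\Big|\le C\sup_{\partial D}|J|.
\end{equation}
We omit the index $y$ when it is fixed.
\begin{mdframed}
Constants denoted by $C$ may depend on $\delta$. They never depend on $|y|\le1$, on the rank of a tensor, or on the order of differentiation.
\end{mdframed}
The norms are invariant under permutations of the slots, and $|S\otimes S'|=|S||S'|$. Contracting a bounded number of slots with a bounded tensor field costs a factor $C$.

\begin{lem}\label{basic}
For invariant tensor fields $S,S'$ of rank $N\ge1$,
\begin{gather}
|\nabla_TS|+|[\nabla,\nabla]S|\le CN|S|,\label{zero}\\
\big|\nabla\langle S,S'\rangle-\langle\nabla S,S'\rangle-\langle S,\nabla S'\rangle\big|\le CN|S||S'|.\label{leib}
\end{gather}
Moreover,
\begin{equation}\label{sob}
\sup_D|R_j|\le C\sum_{i=0}^s(j+1)^{s-i}\|R_{j+i}\|.
\end{equation}
\end{lem}
\begin{proof}
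Since $\mathcal L_TS=0$, the tensor $\nabla_TS$ is a sum of $N$ contractions of $S$ with $\nabla T$. Likewise $[\nabla,\nabla]S$ is a sum of $N$ contractions with $R$. The expression in \eqref{leib} is a sum of $N$ terms, in each of which one factor $h$ is replaced by $\nabla h$.

Write each $\nabla_{E_a}F_\alpha$ as a combination of $F_1,\dots,F_m$ with smooth coefficients. Then $E_a\hat S$ is $\delta^{-1}$ times a subarray of $\widehat{\nabla S}$, plus $N$ terms in which a fixed smooth matrix acts on one index of $\hat S$. By iteration, the derivatives of $\hat R_j$ of order at most $s$ are bounded pointwise by $C\sum_{i\le s}(j+1)^{s-i}|R_{j+i}|$. Now apply the Sobolev inequality on $D$ to each component and sum the squares.
\end{proof}

\subsection{\bf Commutators}
For $j\ge2$ put
$$P_j:=|R_{j-2}|+\sum_{i+l=j-2}\frac{j!}{i!\,l!}\,|R_i||R_l| .$$

\begin{lem}\label{comm}
\begin{itemize}
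\item[(a)] If $R_j'$ arises from $R_j$ by moving one derivative slot to another position among the derivative slots, then $|R_j'-R_j|\le CP_j$.
\item[(b)] $|\Box R_{j-2}|\le CP_j$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Exchanging the slots $r+1$ and $r+2$ changes $R_j$ by $\nabla^r[\nabla,\nabla]R_{j-2-r}$, up to sign. The commutator is a sum of at most $j+2$ contractions of $R\otimes R_{j-2-r}$. By the Leibniz rule and $\binom ri\le\binom{j-2}i$, the change is bounded by
$$C(j+2)\sum_{i+l=j-2}\binom{j-2}{i}|R_i||R_l| .$$
At most $j-1$ exchanges are needed, and permutations preserve the norm. This gives (a).

(b) The tensor $\Box R_{j-2}$ is the trace of $R_j$ over its first two slots. By two applications of (a), it differs by at most $CP_j$ from the trace over the last two derivative slots, which is $\nabla^{j-2}\Box R$. By the Bianchi identities and \eqref{Ein}, $\Box R$ is a linear combination of $R$ and contractions of $R\otimes R$. The Leibniz rule completes the proof.
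\end{proof}

\subsection{\bf Choice of the parameter}
Let $w(y):=1-|y|^2$, and let $\iota_iS$ be the tensor obtained by inserting $X_y$ into the $i$-th slot of $S$. Clearly $|\iota_iS|\le|S|$. The main result of this section says that, for an optimal $y$, a fixed fraction of the slots points in the direction of $X_y$. The computation is a relative of the Kempf--Ness convexity of norms along group orbits \cite{KN}.

\begin{prop}\label{slot}
There is $\delta_0=\delta_0(m)>0$ such that the following holds for $\delta\le\delta_0$. Let $S$ be an invariant tensor field of rank $N\ge1$ which does not vanish identically on $D$. If $y$ maximizes $w(y)^N\|S\|_y$ over $|y|\le1$, then
$$w(y)\ge\frac3{16},\qquad \sum_{i=1}^N\|\iota_iS\|_y^2\ge\frac{N}{2m+2}\,\|S\|_y^2 .$$
\end{prop}
\begin{proof}
(i) The function $Q(y):=\|S\|_y^2$ is a positive polynomial of degree at most $2N$. Let $Q_*$ be its maximum on the ball of radius $1/2$. Chebyshev's extremal inequality, on a line through $0$ and $y$, gives $Q(y)\le4^{2N}Q_*$. By maximality, $w(y)^{2N}Q(y)\ge(3/4)^{2N}Q_*$. Hence $w(y)\ge3/16$. In particular the maximum is interior, and at this point
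\begin{equation}\label{upper}
\Delta_y\log Q\le-2N\Delta_y\log w\le C_mN,
\end{equation}
where $C_m$ depends only on $m$.

(ii) Regard $\hat S$ as a vector of the Hilbert space $L_2(D;(\R^{m+1})^{\otimes N})$, with inner product $(\cdot,\cdot)$. Let $e_{\alpha\alpha'}$ be the matrix units on $\R^{m+1}$. Denote by $Z_a$ the sum over all slots of $e_{0a}$ acting in that slot, and by $\mathsf N_\alpha$ the corresponding sum for $e_{\alpha\alpha}$. Then
$$Z_a^*Z_a-Z_aZ_a^*=\mathsf N_a-\mathsf N_0,\qquad \sum_{\alpha=0}^m\mathsf N_\alpha=N,\qquad(\mathsf N_0\hat S,\hat S)=\sum_{i=1}^N\|\iota_iS\|^2 .$$
Increasing $y_a$ by $\delta t$ replaces $F_0$ by $F_0+tF_a$, and hence $\hat S$ by $\exp(tZ_a)\hat S$. For $q(t):=\|\exp(tZ_a)\hat S\|^2$ one computes
\begin{align*}
q'(0)&=((Z_a+Z_a^*)\hat S,\hat S),\\
q''(0)&=2\|Z_a\hat S\|^2+2(Z_a^2\hat S,\hat S)=\|(Z_a+Z_a^*)\hat S\|^2+((\mathsf N_a-\mathsf N_0)\hat S,\hat S).
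\end{align*}
By the Cauchy--Schwarz inequality, $(\log q)''(0)\ge((\mathsf N_a-\mathsf N_0)\hat S,\hat S)/Q$. Summation over $a$ gives
$$\delta^2\Delta_y\log Q\ge N-(m+1)\,(\mathsf N_0\hat S,\hat S)/Q .$$
Together with \eqref{upper}, this proves the assertion if $C_m\delta^2\le1/2$.
\end{proof}

\section{\bf Regularity of invariant Einstein metrics}

Let $\delta\le\delta_0$, and suppose for contradiction that $\cS\ne\emptyset$.

\subsection{\bf The first order at which an analytic bound fails}
As is customary for analytic estimates of products, cf.\ \cite{AM1}, we use factorials with a polynomial correction. Put
$$M_j:=\frac{j!}{(j+1)^{s+2}},\qquad a_j:=\max_{|y|\le1}w(y)^{j+4}\|R_j\|_y,\qquad B_0:=1+\max_{j\le s}\frac{a_j}{M_j}.$$
Let $L_0\ge1$. The inequality $a_j\le B_0L_0^{(j-s)_+}M_j$ cannot hold for all $j$. Otherwise \eqref{sob} with $y=0$ and Lemma~\ref{crit}(a) would make $g$ analytic over the interior of $D$. Let $k$ be the first index at which it fails. Then $k\to\infty$ as $L_0\to\infty$.

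From now on $y$ is a point at which the maximum defining $a_k$ is attained, and all norms refer to this $y$. We write $X:=X_y$ and $A:=\|R_k\|$. With $L:=L_0/w(y)$ and $B:=B_0w(y)^{-s-4}$ we have
\begin{equation}\label{record}
\|R_j\|\le BL^{(j-s)_+}M_j\quad(j<k),\qquad A>BL^{k-s}M_k .
\end{equation}
By Proposition~\ref{slot}, $1\le B\le C$. All limits below are taken as $L_0\to\infty$, so that $L\to\infty$ and $k\to\infty$. The constants $C$ do not depend on $L_0$.

\begin{lem}\label{small}
We have
\begin{equation}\label{err}
k\|R_{k-1}\|+\|P_k\|+k^{-1}\|P_{k+1}\|+\sup_{\partial D}\big(|R_{k-1}|+|R_k|\big)=o(A).
\end{equation}
\end{lem}
\begin{proof}
Since $kM_{k-1}\le CM_k$, \eqref{record} gives $k\|R_{k-1}\|\le CA/L$.

Let $j\in\{k,k+1\}$ and $i+l=j-2$ with $i\le l$. For large $k$ we have $i+s<k$ and $s\le l<k$. By \eqref{sob} and \eqref{record},
$$\sup_D|R_i|\le CL^i(i+1)^sM_i=\frac{CL^i\,i!}{(i+1)^2},\qquad \|R_l\|\le\frac{CL^{l-s}\,l!}{(j+1)^{s+2}},$$
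where we used $l+1\ge j/2$. Summing over $i$, we obtain $\|P_j\|\le CL^{j-2-s}M_j$. Hence $\|P_k\|\le CA/L^2$ and $\|P_{k+1}\|\le CkA/L$.

Finally, by Lemma~\ref{crit}(a) the boundary term is at most $C^{k+1}k!$, while $A\ge L^{k/2}M_k$ for $k\ge2s$.
\end{proof}

\subsection{\bf A limit functional}
We extract from $R_k/A$ an object which plays the role of a microlocal defect measure \cite{Ger,Tar}. When indices are displayed inside $\langle\cdot,\cdot\rangle$, the inner product is taken in the remaining slots only. Define
$$\Theta_{\mu_1\mu_2\mu_3\nu_1\nu_2\nu_3}:=A^{-2}\big\langle\nabla_{\mu_1}\nabla_{\mu_2}\nabla_{\mu_3}R_{k-3},\nabla_{\nu_1}\nabla_{\nu_2}\nabla_{\nu_3}R_{k-3}\big\rangle .$$
These tensor fields have rank six and are bounded in $L_1(D)$. We pass to a sequence along which $y$ converges and
$$I(\phi):=\lim\int_D\phi\cdot\Theta\,d\sigma$$
exists for every continuous invariant contravariant tensor field $\phi$ of rank six over $D$. Then $X$ and $h$ converge smoothly. Inside $I$, these letters denote the limits.

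A \emph{symbol} is a homogeneous polynomial in $\xi$ with continuous coefficients over $D$. Besides $p,\tau,e,\pi_X$, we use the symbols
$$x:=\xi(X),\qquad h=x^2+\delta^2e,\qquad \dot h:=\xi_\mu\xi_\nu\xi_\rho\nabla^\mu h^{\nu\rho}=2x\pi_X+2\delta^2\sum_a\xi_a\pi_{E_a}.$$

\begin{prop}\label{lim}
The value $I(\phi)$ depends only on the symmetric part of $\phi$. Thus $I$ is a linear functional on symbols of degree six. It has the following properties.
\begin{itemize}
\item[(a)] $I(q^2)\ge0$ for all cubic symbols $q$.
\item[(b)] $I$ vanishes on multiples of $p$ and on multiples of $\tau$.
\item[(c)] $I(h^3)=1$ and $I(x^2h^2)\ge1/(2m+2)$.
\item[(d)] $I(x^3\dot h)=0$.
\end{itemize}
\end{prop}
\begin{proof}
Throughout, $V:=R_{k-1}$.

(i) \emph{Symmetry.} By Lemma~\ref{comm}(a) and \eqref{err}, $I$ is invariant under permutations of the indices $\mu_i$, and of the indices $\nu_i$. It remains to exchange $\mu:=\mu_1$ and $\nu:=\nu_1$. Abbreviate $V':=V_{\mu_2\mu_3}$ and $V'':=V_{\nu_2\nu_3}$. By the Leibniz rule, as in \eqref{leib},
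\begin{align*}
\langle\nabla_\mu V',\nabla_\nu V''\rangle-\langle\nabla_\nu V',\nabla_\mu V''\rangle
&=\nabla_\mu\langle V',\nabla_\nu V''\rangle-\nabla_\nu\langle V',\nabla_\mu V''\rangle\\
&\quad-\langle V',[\nabla_\mu,\nabla_\nu]V''\rangle+O(k|V||R_k|).
\end{align*}
Contract with a smooth $\phi$ and integrate by parts. By \eqref{div} and \eqref{zero}, the result is bounded by a constant depending on $\phi$ times
$$k\|V\|A+k\|V\|^2+\sup_{\partial D}|V||R_k|=o(A^2).$$
Continuous $\phi$ are handled by approximation.

(ii) \emph{Properties} (a) \emph{and} (b). The contraction of $q\otimes q$ with $\Theta$ is a squared norm, which gives (a). Contracting $R_k$ with $g^{\mu_1\mu_2}$ gives $\Box R_{k-2}$, and contracting it with $T^{\mu_1}$ gives $\nabla_TV$. By Lemma~\ref{comm}(b), \eqref{zero} and \eqref{err}, both have norm $o(A)$. This gives (b).

(iii) \emph{Property} (c). By the definition of the norms, $I(h^3)=1$ and $I(x^2h^2)=\lim A^{-2}\|\iota_1R_k\|^2$. For $i\le k$, Lemma~\ref{comm}(a) gives $\|\iota_iR_k\|\le\|\iota_1R_k\|+C\|P_k\|$. Hence, by Proposition~\ref{slot},
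$$\frac{k+4}{2m+2}A^2\le k\big(\|\iota_1R_k\|+o(A)\big)^2+4A^2 .$$
Divide by $kA^2$ and pass to the limit.

(iv) \emph{Property} (d). Consider the Morawetz current
$$J^\mu:=X^\rho X^\sigma\Big(X^\nu\langle\nabla^\mu V_\rho,\nabla_\nu V_\sigma\rangle-\tfrac12X^\mu\langle\nabla^\nu V_\rho,\nabla_\nu V_\sigma\rangle\Big).$$
The inner products involve $k+2$ factors $h$. We sort the terms of $\nabla_\mu J^\mu$ according to the factor that is differentiated.

Differentiating a displayed factor $X$ gives $O(|R_k|^2)$. Differentiating the factors $\nabla V$ gives, by the symmetry in $\rho$ and $\sigma$,
$$X^\rho X^\sigma X^\nu\Big(\langle\Box V_\rho,\nabla_\nu V_\sigma\rangle+\langle\nabla^\mu V_\rho,[\nabla_\mu,\nabla_\nu]V_\sigma\rangle\Big)=O\big((P_{k+1}+k|V|)|R_k|\big).$$
The four factors $h$ in the curvature slots contribute $O(|R_k|^2)$. There remain $k-2$ factors $h$ in derivative slots. When one of them is differentiated, we move its slot to the third position in both copies of $R_k$. By Lemma~\ref{comm}(a) the error is $O(P_k|R_k|)$ for each slot, and all $k-2$ terms become equal to $A^2W$, where
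$$W:=X^{\mu_2}X^{\nu_2}\Big(X^{\nu_1}\nabla^{\mu_1}h^{\mu_3\nu_3}-\tfrac12g^{\mu_1\nu_1}\nabla_Xh^{\mu_3\nu_3}\Big)\Theta_{\mu_1\mu_2\mu_3\nu_1\nu_2\nu_3}.$$
Therefore \eqref{div} yields
$$(k-2)A^2\Big|\int_DW\,d\sigma\Big|\le CA\big(A+\|P_{k+1}\|+k\|V\|+k\|P_k\|\big)+C\sup_{\partial D}|R_k|^2 .$$
By \eqref{err} the right-hand side is $o(kA^2)$. Hence $I\big(x^3\dot h-\frac12\,p\,x^2\,\nabla_Xh\big)=0$, and (d) follows from (b).
\end{proof}

\subsection{\bf Proof of Theorem~\ref{T1}}
We show that the properties in Proposition~\ref{lim} are incompatible for small $\delta$. The constants $C_1,C_2,\dots$ below depend only on $g$, $D$, $X_0$, the $E_a$ and $c$. In particular they do not depend on $\delta$.

By (a), the Cauchy--Schwarz inequality holds for the form $(q,q')\mapsto I(qq')$ on cubic symbols. Also $I(\gamma^2q^2)\le\sup\gamma^2\cdot I(q^2)$ for continuous functions $\gamma$. Taking the square root of its matrix, we can write any nonnegative quadratic symbol as a finite sum of squares of linear symbols. Hence $I$ is nonnegative on products of three nonnegative quadratic symbols. In particular,
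$$b_j:=I(x^{2j}e^{3-j})\ge0,\qquad 0\le j\le3 .$$
Multiply \eqref{pos} by $x^4$ and use (b) and (d). This gives
$$c\,b_2\le I(x^4\pi_X)=-\delta^2\sum_aI(x^3\xi_a\pi_{E_a}).$$
The sum $\sum_ax^3\xi_a\pi_{E_a}$ is a combination of the products $(x^2\xi_a)(x\xi_{a'}\xi_{a''})$, with continuous coefficients independent of $\delta$ and $y$. So $c\,b_2\le C_1\delta^2(b_1b_2)^{1/2}$, and thus $b_2\le C_2\delta^4b_1$. On the other hand,
$$b_1=\sum_aI\big((x^2\xi_a)(e\xi_a)\big)\le(b_0b_2)^{1/2}.$$
Finally $b_3\le C_3b_2$, because $x^2\le C_3e$. These three inequalities imply
$$b_1\le C_2\delta^4b_0,\qquad b_2\le C_2^2\delta^8b_0,\qquad b_3\le C_3C_2^2\delta^8b_0 .$$
Expanding $I(h^3)=1$ gives $\delta^6b_0\le1$. By (c) we conclude that
$$\frac1{2m+2}\le I(x^2h^2)=b_3+2\delta^2b_2+\delta^4b_1\le C_4\delta^8b_0\le C_4\delta^2 .$$
This is false if $\delta\le\delta_0$ was chosen with $C_4\delta^2<1/(2m+2)$. Hence $\cS=\emptyset$, and Theorem~\ref{T1} is proved. \qed

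\section{\bf Extension of Killing fields}

We use K.~Nomizu's theorem \cite{Nom}, see \cite{Chr} for the Lorentzian case. It states that on a connected, simply connected analytic pseudo-Riemannian manifold, a Killing field on a connected open subset extends to a global Killing field. By Lemma~\ref{crit}(b), $M$ carries the required analytic structure as soon as $\cS=\emptyset$.

\subsection{\bf Proof of Theorem~\ref{T2}}
Choose a collar of $\partial\bar\Sigma$ over which $K$ is defined. The Killing field $[T,K]$ vanishes on the hypersurface $\cH$. Its skew-symmetric derivative then vanishes on $\cH$ too, and so $[T,K]=0$ over the collar.

(a) Let $\nu$ be a future timelike, hence outward, vector at a point of $\cH$. By the Killing equation,
$$\nu\big(g(K,K)\big)=-2g(\nabla_KK,\nu)=-2\kappa\,g(K,\nu)>0 .$$
The function $g(K,K)$ is invariant and $\partial\bar\Sigma$ is compact. So we may shrink the collar to a closed one, over which $K$ is timelike except on $\cH$. By (A2), $T$ is timelike outside a compact subset of $\bar\Sigma$. Lemma~\ref{crit}(c) now shows that $\cS$ is a compact subset of $\Sigma$, contained in $\{g(T,T)\ge0\}$. By Theorem~\ref{T1} it is empty.

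(b) Fix a component $\cH_0$ of $\cH$. By Nomizu's theorem there is a Killing field $Y$ on $M$ which equals $K$ over the collar of $\cH_0$. The Killing field $[T,Y]$ vanishes on an open set, hence everywhere. Along the lines of the collar, $(Y,\nabla Y)$ solves a linear differential equation whose coefficients are smooth up to $\cH$. Therefore $Y$ extends smoothly to $\bar M$.

On $\cH$ the function $u:=g(Y,K)$ satisfies $Ku=\kappa u$. It descends to the compact manifold $\partial\bar\Sigma$, so it vanishes at its maximum and at its minimum. Thus $u=0$, and $Y$ is tangent to all of $\cH$.

Since $Y$ commutes with $T=\partial_t$, it is complete if its projection to $\bar\Sigma$ is. The functions $g(T,T)$, $g(T,Y)$ and $g(Y,Y)$ are constant along the orbits of $Y$. By (A2), a projected orbit with $g(T,T)\neq-\ell$ stays in a compact set. A projected orbit with $g(T,T)=-\ell$ has constant speed in the quotient metric, so it cannot reach infinity in finite time. Hence $Y$ is complete.

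(c) Choose $\cH_0$ such that $T$ is not everywhere tangent to its generators. Then $T$ and $Y$ are linearly independent over $\R$. Let $\psi_t$ and $\varphi_r$ be their flows. The isometry group of $M$ is a Lie group, and its orbit maps into the frame bundle are closed embeddings \cite[Chapters~I and~II]{Kob}. The closure of $\{\psi_t\varphi_r\}$ is a connected abelian Lie group, hence the product of a vector space and a torus. It suffices to show that the torus is nontrivial. If it were trivial, $(t,r)\mapsto\psi_t\varphi_r$ would be an injective linear map, and therefore proper.

For small $\varepsilon>0$, let $\mathcal C$ be the level set $\{g(Y,Y)=-\varepsilon\}$ in the collar belonging to $\cH_0$. It is nonempty and compact, and it avoids both ends of the collar. Hence it is invariant under the projected flow of $Y$. Fix $z\in\{0\}\times\mathcal C$. For every $r\in\R$ there is $t(r)$ with $\psi_{t(r)}\varphi_r(z)\in\{0\}\times\mathcal C$. These isometries preserve $Y$, and hence the form $g+2\varepsilon^{-1}Y^\flat\otimes Y^\flat$, which is positive definite over $\mathcal C$. So they map a frame at $z$ into a compact set of frames, and they form a relatively compact family. As $r$ is unbounded, this contradicts properness. \qed

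\subsection{\bf Proof of Theorem~\ref{T3}}
By Lemma~\ref{crit}(c), $\cS$ is a closed subset of the compact set $(\R/\Z)\times\mathcal C$. By Theorem~\ref{T1} it is empty, and Nomizu's theorem extends $K$. \qed

\subsection{\bf The hypothesis on null dust}
Call an invariant function $f$ \emph{pseudoconvex} over a compact set $\mathcal C$ if $\nabla^2f(\xi,\xi)>0$ for all $\xi\in\cN|_{\mathcal C}$ with $g(df,\xi)=0$. In this case $X=\nabla e^{\Lambda f}$ satisfies
$$\pi_X(\xi)=\Lambda e^{\Lambda f}\big(\nabla^2f(\xi,\xi)+\Lambda\,g(df,\xi)^2\big)>0\quad\text{on }\cN|_{\mathcal C}$$
for large $\Lambda$. So $\mathcal C$ traps no null dust.

\begin{remark}
The converse fails. Let $\mathbb T$ be the quotient of $\R^2$ by the lattice generated by $(2,1)$ and $(-1,2)$. Let $\Gamma\subset\mathbb T$ be the union of the images of $[0,3]\times\{0\}$ and $\{0\}\times[-1,2]$. These segments meet at four points, and each endpoint of one is an interior point of the other. Take
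$$M=\R\times(\R/\Z)\times\mathbb T,\qquad g=dt^2-d\phi^2+dx_1^2+dx_2^2,$$
with $T=\partial_t$ and $\mathcal C=(\R/\Z)\times\Gamma$. Every point of $\mathcal C$ is interior to a zero-energy null segment lying in $\mathcal C$. Hence any function fails to be pseudoconvex at its maximum on $\mathcal C$.

Now choose a vector field $X$ on $\mathbb T$ with $X^1=x_1$ near the first segment and $X^2=x_2$ near the second. Its symmetrized derivative is the identity near the four junctions, and has tangential entry $1$ along $\Gamma$. Away from the junctions, add large multiples of $x_2\partial_2$ along the first segment and of $x_1\partial_1$ along the second, with nonnegative cutoffs. The symmetrized derivative becomes positive definite on $\Gamma$. Thus $\mathcal C$ traps no null dust.
\qed
\end{remark}

\begin{remark}
Consider the Myers--Perry metric \cite{MP} in dimension $n+1\ge5$, with a single rotation parameter $a$ and horizon radius $r_+\ge|a|$. Put $\Delta=r^2+a^2-\mu r^{4-n}$, where $\mu>0$ is the mass parameter. Along a null geodesic of zero energy, separation of variables gives
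$$\Delta\,\xi_r^2=U(r):=\frac{a^2\xi_\phi^2}{\Delta}-\frac{a^2J^2}{r^2}-\mathcal K,\qquad \mathcal K:=\xi_\theta^2+\frac{\xi_\phi^2}{\sin^2\theta}+\frac{J^2}{\cos^2\theta}.$$
Here $J$ is the angular momentum on the sphere $S^{n-3}$, and $\xi_\phi$, $J$ and $\mathcal K$ are conserved. At a turning point $U=0$, so $a^2\xi_\phi^2/\Delta$ is positive and at least $J^2(r^2+a^2)/r^2$. Moreover $\Delta'/\Delta>2r/(r^2+a^2)$ for $r>r_+$. At such a point we therefore have
$$U'(r)<\frac{2J^2(a^2-r^2)}{r^3}\le0 .$$
Hence $-r$ is pseudoconvex, and no compact subset of the exterior traps null dust.
\qed
\end{remark}

\end{document}
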